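\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bF}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bA}{\mathbb A}
\newcommand{\bU}{\mathbf U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Pseudofree dihedral actions on spheres and the order of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dihedral group of order $2m$ acts pseudofreely on $S^n$, $n\geq 3$, exactly when $n$ is even, $m$ is odd, and $2$ has odd order modulo $m$. In particular, the dihedral group of order $14$ acts smoothly and pseudofreely on $S^6$. This settles a question of Kulkarni and corrects the answer published in 2011. We also determine all the finite groups which act pseudofreely on some sphere of dimension at least three.
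\end{abstract}

\maketitle

\section{Introduction}

Write $D_m=\la a,b\mid a^m=b^2=1,\ bab=a^{-1}\ra$ for the dihedral group of order $2m$. An action of a finite group on a closed manifold is \emph{pseudofree} if every non-identity element has finitely many fixed points. By Milnor \cite{Mi}, no dihedral group acts freely on a sphere, but all of them act pseudofreely on $S^2$. Kulkarni \cite[Theorem 7.4]{Ku} proved that an orientation-preserving pseudofree action on a mod $2$ homology $2k$-sphere, $k>1$, is either semifree with two fixed points or an action of some $D_m$ with $m$ odd. He asked whether the dihedral case occurs. Edmonds \cite{Ed} excluded locally linear examples on $S^{2k}$ for $k$ even, and conjectured that there are none for $k$ odd. Hambleton \cite[Theorem A]{Ha2} then stated that $D_p$, for $p$ an odd prime, has no such action on $S^{2k}$ for any $k>1$. We find that the answer depends on the prime.

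\begin{thma}
For $m\geq 2$ and $n\geq 3$, the following are equivalent.
\begin{enumerate}
\item $D_m$ acts pseudofreely by homeomorphisms on some closed topological manifold with the mod $2$ homology of $S^n$.
\item $D_m$ acts pseudofreely and locally linearly on $S^n$.
\item $n$ is even, $m$ is odd, and $2$ has odd multiplicative order modulo $m$.
\end{enumerate}
If these conditions hold and $n\neq 4$, there is a smooth pseudofree action on the standard sphere. A pseudofree action of $D_m$ on $S^n$ preserves orientation if and only if $n\equiv 2\pmod 4$.
\end{thma}

The values of $m$ which occur are $7,23,31,47,49,71,73,\dots$. They include all primes $p\equiv 7\pmod 8$, and no prime $p\equiv\pm3\pmod 8$. Combining Theorem A with Kulkarni's theorem, and looking at the tangent representation in the semifree case, we obtain:

\begin{corollary}
A finite group acts pseudofreely and locally linearly on $S^{2k}$, $k>1$, preserving orientation, if and only if it acts freely and orthogonally on $S^{2k-1}$, or it is one of the groups $D_m$ in Theorem A and $k$ is odd.
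\end{corollary}

Madsen, Thomas and Wall \cite{MTW} showed that a finite group acts freely on some sphere precisely when its subgroups of order $p^2$ and $2p$ are cyclic, for all primes $p$. Here is the pseudofree counterpart.

\begin{thmb}
A finite group $G$ acts pseudofreely by homeomorphisms on some sphere of dimension at least three if and only if its subgroups of order $p^2$ are cyclic, for all primes $p$, and either
\begin{enumerate}
\item $G$ contains no $D_p$ with $p$ an odd prime, or
\item $|G|\equiv 2\pmod 4$, and $2$ has odd order modulo every odd prime $p$ for which $G$ contains $D_p$.
\end{enumerate}
\end{thmb}

We do not decide whether the actions on $S^4$ in Theorem A can be smooth. In Theorem B we do not determine the possible dimensions.

\begin{remark}
Theorem A contradicts \cite[Theorem A]{Ha2} when $2$ has odd order modulo $p$. For the other primes it confirms that result, without assuming local linearity and for all mod $2$ homology spheres. The proof in \cite{Ha2} reduces to Hambleton--Pedersen \cite[Theorem 7.11]{HP}. That theorem asserts that a $D_p$-action on a sphere, free off a standard proper subsphere $S(V)$ and linear on it, can exist only if $V$ contains the sign representation $\bR_-$ at least twice. Our actions with $n\equiv0\pmod 4$ are counterexamples with $V=\bR_-$. Their joins with the standard circle $S(W)$ are counterexamples with $V=W\oplus\bR_-$, the case used in \cite{Ha2}. No result of \cite{Ha2} or \cite{HP} is used below.

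The source of the arithmetic condition is easy to describe. Cut the sphere into two halves which are exchanged by $b$. Milnor's obstruction, in the semicharacteristic form given by Lee \cite{Le}, then lives on the dividing hypersurface. It has to be shared between the two halves, in the form $E\oplus bE$ for an $\bF_2\la a\ra$-module $E$. This is possible exactly when $b$ fixes no non-trivial simple module. For $p=7$ it exchanges the two cubic factors of $x^7-1$ over $\bF_2$.
\end{remark}

\section{The quadratic form of an involution}

In Sections 2--5 we take $G=D_m$ with $m$ odd, unless otherwise stated, and put $H=\la a\ra$. The non-trivial elements of $H$ are \emph{rotations}, and the elements of $G-H$ are \emph{reflections}. Homology has coefficients in $\bF_2$ unless others are shown, and $x\cdot y$ is the intersection number. Manifolds are topological unless called smooth. We use topological transversality \cite{KS,Qu} in the orbit manifolds of free actions.

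The following function goes back to Browder and Livesay \cite{BL}.

\begin{lemma}\label{q}
Let $t$ be a free involution on a $2k$-manifold $Y$ without boundary. There is a function $q_t\colon H_k(Y)\to\bF_2$, natural for inclusions of invariant open sets, with these properties.
\begin{enumerate}
\item $q_t(x+y)=q_t(x)+q_t(y)+x\cdot ty$.
\item $q_t(x)=0$ if $x$ is carried by a set disjoint from its $t$-translate.
\item If $x$ is represented by an immersion $\varphi$ transverse to $t\varphi$, then $q_t(x)$ counts the unordered pairs $\{u,v\}$ with $\varphi(u)=t\varphi(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ exchange the factors of $Y^2$. The graph $\Gamma$ of $t$ is $T$-invariant and misses the diagonal $\Delta$, so $T$ freely permutes the singular simplices which meet $\Gamma$. Hence the invariants of $C_*(Y^2,Y^2-\Gamma)$ are identified with its coinvariants. By excision, they compute the homology of $(Y^2-\Delta)/T$ relative to the complement of the codimension $2k$ submanifold $\Gamma/T$. An invariant $2k$-cycle therefore has an intersection number with $\Gamma/T$.

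For a $k$-cycle $z$, let $q_t(z)$ be this number for the shuffle product $z\times z$. Naturality and (1)--(3) hold at the level of cycles. If $z$ is the boundary of one simplex, then $z\times z$ comes from an invariant cycle in $\Delta^{k+1}\times\Delta^{k+1}$. That cycle bounds its cone from an invariant point, so $q_t(z)=0$. By (1), $q_t$ passes to homology.
\end{proof}

If $k\geq2$ and $t$ has finitely many fixed points, then $q_t$ is still defined, since $H_k(Y)=H_k(Y-Y^t)$.

For a finite-dimensional $\bF_2H$-module $E$, let $\tr E\in\bF_2$ be the trace of $a$. It is additive in exact sequences and vanishes on free modules. For free actions the next lemma is due to Montgomery and Yang; see Nakaoka \cite[Theorem 1]{Na} and compare \cite{Le,Mi}. The proof adapts the coincidence method of Milnor and Nakaoka.

\begin{lemma}\label{trace}
Suppose that $G$ acts pseudofreely on a closed manifold $N$ of dimension $2j+1\geq3$, and that $a$ has no fixed points. Then $\sum_{i\leq j}\tr H_i(N)=0$.
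\end{lemma}

\begin{proof}
Choose $g\in H$ with $g^{-2}=a$. The involution $t=b\times b$ of $N\times N$ has finitely many fixed points. It takes the graph $\Gamma_g$ to the disjoint graph $\Gamma_{g^{-1}}$, so $q_t[\Gamma_g]=0$.

Let $\{x_\alpha\}$ be a homogeneous basis of $\bigoplus_{i\leq j}H_i(N)$, and $\{x_\alpha^*\}$ the dual basis of $\bigoplus_{i>j}H_i(N)$. Then $[\Gamma_g]=\gamma+\gamma'$, where
$$\gamma=\sum x_\alpha\times gx_\alpha^*,\qquad \gamma'=\sum x_\alpha^*\times gx_\alpha .$$
By general position, each $x_\alpha$ is carried by a set disjoint from its $b$-translate. So $q_t$ vanishes on each term. Two terms of the same sum pair to zero for degree reasons, and hence $q_t(\gamma)=q_t(\gamma')=0$. Finally, $t\gamma'=\sum x_\alpha^*\times g^{-1}x_\alpha$ is the corresponding part of $[\Gamma_{g^{-1}}]$. Therefore
$$0=q_t[\Gamma_g]=\gamma\cdot t\gamma'=\sum gx_\alpha^*\cdot g^{-1}x_\alpha=\sum x_\alpha^*\cdot ax_\alpha.\qedhere$$
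\end{proof}

\begin{lemma}\label{halves}
Let $G$ act pseudofreely on a closed $2k$-manifold $Y$, $k\geq2$, with no point fixed by both a rotation and a reflection. Assume that the action is smooth, or that the reflections act freely. Then $Y$ is the union of compact $H$-invariant submanifolds $Y_+$ and $Y_-=bY_+$, meeting along their common boundary $N$, on which $H$ acts freely. The image $A$ of $H_k(Y_+)\to H_k(Y)$ satisfies $A^\perp=bA$, and $q_t$ vanishes on $A$ and on $bA$ for every reflection $t$.
\end{lemma}

\begin{proof}
Choose an equivariant map $\phi\colon Y\to\bR_-$ which equals $\pm1$ near the fixed points of rotations. In a linear chart around each fixed point of a reflection, take it to be a non-zero linear function. Elsewhere $\phi$ is a section of a line bundle over the orbit manifold, and we make it transverse to zero. Put $Y_\pm=\{\pm\phi\geq0\}$.

By duality, $A^\perp$ is the kernel of $H_k(Y)\to H_k(Y,Y_-)\cong H_k(Y_+)^*$, which is $bA$. The last assertion follows from Lemma \ref{q}(2), since each reflection exchanges the interiors of $Y_+$ and $Y_-$.
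\end{proof}

\section{The obstruction}

In this section $G=D_p$, for $p$ an odd prime, acts pseudofreely on a closed manifold $M$ with the mod $2$ homology of $S^n$, $n\geq3$. We use the Lefschetz formula in the following form \cite{Br}. If a homeomorphism of prime order of a compact manifold has finitely many fixed points, then their number is its Lefschetz number.

\begin{lemma}\label{nofix}
The dimension $n=2k$ is even, $a$ has exactly two fixed points, and $b$ exchanges them.
\end{lemma}

\begin{proof}
The manifold $M$ is a rational homology sphere and $a$ has odd order, so $a$ has $1+(-1)^n$ fixed points. If $n$ were odd, Lemma \ref{trace} would give $1=0$.

Suppose that $G$ fixes a point. Let $B$ be a compact invariant codimension zero submanifold which is a neighbourhood of this point and contains no other singular point. The Mayer--Vietoris sequence and Alexander duality give
$$\widetilde H_i(\partial B)\cong\widetilde H_i(B)\oplus\widetilde H_{n-1-i}(B)^*\qquad(i\leq n-2).$$
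Since $a$ is conjugate to $a^{-1}$, a $G$-module and its dual have the same trace. So $\sum_{i<k}\tr H_i(\partial B)$ is the Lefschetz number of $a$ on $B$, reduced mod $2$. This number is $1$, contrary to Lemma \ref{trace}.
\end{proof}

\begin{proposition}\label{odd}
The order of $2$ modulo $p$ is odd.
\end{proposition}

\begin{proof}
Suppose not, so that $-1$ is a power of $2$ modulo $p$. A matrix over $\bF_2$ has the same trace as its square. Hence $a$ and $a^{-1}$ have the same trace on every $\bF_2H$-module. In particular,
\begin{equation}\label{sym}
\tr E^*=\tr E,\qquad \tr bE=\tr E,
\end{equation}
where in the second formula $E$ is an $H$-submodule of a $G$-module.

We first remove the fixed points of the reflections. Choose a compact $b$-invariant codimension zero submanifold $B$ which is a neighbourhood of $M^b$, and whose $H$-translates are disjoint. (Take $B=\emptyset$ if $M^b=\emptyset$.) This is possible by Lemma \ref{nofix}. Put
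$$Y_0=M-\Int(HB),\qquad Y_1=G\times_{\la b\ra}(M-\Int B).$$
Both have boundary $G\times_{\la b\ra}\partial B$. The reflections act freely on the closed manifold $Y=Y_0\cup Y_1$.

Let $L$ be the image of $H_k(Y_0)$ in $H_k(Y)$; it is a $G$-submodule. Since $H_k(M-M^b)=0$, naturality shows that $q_b$ vanishes on $L$, and so $L\subseteq L^\perp$. By duality, $L^\perp$ is the image of $H_k(Y_1)$. The intersection form vanishes there, because $Y_1$ is a union of copies of a submanifold of $M$. Thus $L=L^\perp$.

The sequence of the pair $(Y,Y_1)$ now reads
$$0\to L^*\to H_k(Y,Y_1)\to H_{k-1}(Y_1)\to H_{k-1}(Y)\to\cdots .$$
We have $H_*(Y,Y_1)=H_*(M,HB)$, and the $H$-modules $H_*(Y_1)$ and $H_*(HB)$ are free. Using also the sequence of $(M,HB)$, we get
\begin{equation}\label{first}
\tr L+\sum_{i<k}\tr H_i(Y)=\sum_{i\leq k}\tr H_i(M,HB)=\tr H_0(M)=1.
\end{equation}

Next apply Lemma \ref{halves} to $Y$. The quotient $H_k(Y)/(A+bA)$ is dual to $A\cap bA$, so there is an exact sequence
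$$0\to(A\cap bA)^*\to H_{k-1}(N)\to H_{k-1}(Y_+)\oplus H_{k-1}(Y_-)\to H_{k-1}(Y)\to\cdots.$$
The traces for $Y_+$ and $Y_-$ cancel, by \eqref{sym}. Lemma \ref{trace} for $N$ gives
\begin{equation}\label{second}
\tr(A\cap bA)+\sum_{i<k}\tr H_i(Y)=0.
\end{equation}

It remains to compare $A\cap bA$ with $L$. Extend scalars to $\overline\bF_2$. The operator $a$ is self-adjoint for the non-singular pairing $x\cdot by$, so its eigenspaces split $q_b$ orthogonally. The subspaces $A$, $bA$ and $L$ are $a$-invariant, totally singular for $q_b$, and of half dimension. Their intersections with each eigenspace therefore have half its dimension.

In a non-singular quadratic space of dimension $2r$, the totally singular $r$-planes form two families. Two such planes are in the same family exactly when their intersection has dimension congruent to $r$ mod $2$ \cite[Chapter III]{Ch}. So for any three of them, the dimensions of the pairwise intersections add up to $r$ mod $2$. Apply this in each eigenspace, multiply by the eigenvalue, and add. The result is
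$$\tr(A\cap bA)+\tr(A\cap L)+\tr(bA\cap L)=\tr L.$$
The second and third terms cancel by \eqref{sym}. Now \eqref{first} contradicts \eqref{second}.
\end{proof}

\begin{proof}[The proof of Theorem A, non-existence]
Assume (1). Recall Borel's formula \cite[Chapter XIII]{Bo} for $(\bZ/p)^2$ acting on a mod $p$ homology $n$-sphere:
\begin{equation}\label{borel}
n-r=\sum_{i=0}^{p}(r_i-r).
\end{equation}
Here $r$ and $r_i$ are the dimensions of the fixed homology spheres of the group and of its subgroups of order $p$. For a pseudofree action they lie in $\{-1,0\}$. With $p=2$ this forces $n\leq2$, so $m$ is odd.

Lemma \ref{nofix} and Proposition \ref{odd} apply to $D_p\subseteq D_m$ for each prime $p\mid m$. The order of $2$ modulo a power of $p$ is its order modulo $p$ times a power of $p$. So (3) holds.

Suppose now that $M=S^{2k}$, and consider $D_p$ for one prime $p\mid m$. Let $\Omega\simeq S^{2k-1}$ be the complement of the two fixed points of $H=\bZ/p$. Since $H^{2k}(\Omega/H;\bZ)=0$, the transgression $H^{2k-1}(\Omega;\bZ)\to H^{2k}(H;\bZ)=\bZ/p$ is onto. It commutes with $b$, which acts on the target by $(-1)^k$. As $b$ exchanges the ends of $\Omega$, its degree on $S^{2k}$ is $(-1)^{k+1}$. This proves the statement about orientation (compare \cite{Ed}).
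\end{proof}

\section{The surgery kernel}

Let $G=D_m$ with $m$ odd, and let $k\geq2$. Define $w\colon G\to\{\pm1\}$ by $w(a)=1$ and $w(b)=(-1)^{k+1}$, and give $\bZ G$ the involution $\bar g=w(g)g^{-1}$. A \emph{form} is a non-singular $(-1)^k$-quadratic form $(P,\lambda,\mu)$, as in \cite[\S5]{Wa}, on a finitely generated projective module. Its \emph{Arf invariant} is that of the form over $\bF_2$ obtained by augmentation. We write $\bH(Q)$ for the hyperbolic form on $Q\oplus Q^*$, and $\bZ_\ell$ for the $\ell$-adic integers.

Two standard facts are needed. The completions $P\otimes\bZ_\ell$ are free, all of the same rank \cite{Sw}. Forms over $\bZ_\ell G$ which are isometric modulo the radical are isometric \cite{Wa3}, \cite[II.4.6]{Kn}.

\begin{lemma}\label{genus}
Let $P$ be a form over $\bZ G$, and let $P_0=\bH(\bZ G^r)$. If $P$ and $P_0$ are isometric over $\bF_2G/\mathrm{rad}$, then they are isometric over $\bZ G$.
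\end{lemma}

\begin{proof}
We may assume $r\geq1$. Let $F$ be $\bQ$, or $\bF_\ell$ with $\ell$ odd. Then
$$FG/\mathrm{rad}=F\times F\times\textstyle\prod M_2(F_i),$$
where the factors come from the trivial, sign and two-dimensional representations. If $k$ is odd, the involution is of orthogonal type on each factor, and $\lambda$ is skew-hermitian. If $k$ is even, the involution exchanges the first two factors and is the adjugate $g\mapsto\det(g)g^{-1}$ on the others, and $\lambda$ is hermitian.

By Morita equivalence, a form over this ring consists of alternating forms over fields, together with a dual pair of $F$-spaces when $k$ is even. So a form on a free module is determined by its rank. We may therefore identify $P\otimes\bQ$ with $P_0\otimes\bQ$ isometrically. By the two facts above, there are also isometries $g_\ell\colon P_0\otimes\bZ_\ell\to P\otimes\bZ_\ell$ of quadratic forms for all primes $\ell$, including $2$.

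Let $\bU$ be the isometry group of $P_0\otimes\bQ$, as an algebraic group over $\bQ$. It is a product of split symplectic groups over number fields, with one further factor $GL_{2r}$ when $k$ is even. The family $(g_\ell)$ is a finite adelic point of $\bU$. The automorphisms of the forms $P_0\otimes\bZ_\ell$, preserving $\mu$ as well as $\lambda$, make up an open subgroup $\mathcal K\subset\bU(\bA_f)$. We claim that
$$\bU(\bA_f)=\bU(\bQ)\,\mathcal K.$$

Strong approximation \cite[Theorem 7.12]{PR} says that the rational points of a product of split symplectic and special linear groups are dense in its finite adelic points. This proves the claim for $k$ odd. For $k$ even we must also treat the determinant of the factor $GL_{2r}$. Given $s\in\bZ_\ell^\times$, put
$$u=1+\tfrac{s-1}{2}(1+b)\in(\bZ_\ell G)^\times.$$
Multiplying one hyperbolic pair by $u$ and $\bar u^{-1}$ gives an automorphism of determinant $s$. Since $\bA_f^\times=\bQ^\times\prod\bZ_\ell^\times$, the claim follows from strong approximation for the kernel of the determinant.

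Write $(g_\ell)=\gamma\kappa$ with $\gamma\in\bU(\bQ)$ and $\kappa\in\mathcal K$. Then $\gamma$ maps $P_0$ onto $P$ and preserves $\lambda$ and $\mu$, because it does so after completion at every prime.
\end{proof}

\begin{proposition}\label{hyp}
Assume that $2$ has odd order modulo $m$. Let $M$ be a closed $(k-1)$-connected $2k$-manifold with a $G$-action as in Lemma \ref{halves}, with orientation character $w$. Suppose that $P=H_k(M;\bZ)$ carries a form in which $\lambda$ is the equivariant intersection pairing, and $\mu(x)$ is the self-intersection number, in the orbit space of the free part, of an immersed sphere representing $x$. If the restriction of this form to $\la b\ra$ has Arf invariant zero, then $P\cong\bH(\bZ G^r)$ for some $r$.
\end{proposition}

\begin{proof}
Let $e=\sum_{h\in H}h\in\bF_2H$. This central idempotent splits $\bF_2G$ as $\bF_2\la b\ra\times R$, where $R$ is semisimple and its simple factors are invariant under the involution. Correspondingly $H_k(M)=P/2P$ is an orthogonal sum $P'\perp P''$ of forms on free modules of the same rank. This rank is even, say $2r$, since augmentation gives a non-singular quadratic form over $\bF_2$.

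The primitive idempotents of $\bF_2H$ correspond to the orbits of multiplication by $2$ on $\bZ/m$. By hypothesis, no non-zero orbit is stable under multiplication by $-1$. So there is an idempotent $f\in\bF_2H$ with
$$f+\bar f=1-e,\qquad f\bar f=0,\qquad bfb=\bar f.$$

Take $A\subseteq H_k(M)$ as in Lemma \ref{halves}, and let $x,y\in A$. Modulo $2$, the coefficient of a reflection $t$ in $\lambda(x,y)$ is $x\cdot ty=0$. Its coefficient in $\mu(x)$ is $q_t(x)=0$, by Lemma \ref{q}(3). Thus $\lambda(x,y)$ and $\mu(x)$ are represented by elements of the commutative ring $\bF_2H$, and
$$\lambda(fx,fy)=f\lambda(x,y)\bar f=0,\qquad \mu(fx)=f\mu(x)\bar f=0 .$$
It follows that $\lambda$ and $\mu$ vanish on the $R$-module $Q=fA\oplus bfA\subseteq P''$.

The idempotent $f$ is self-adjoint for the pairing $x\cdot by$, and $A$ is its own annihilator for this pairing. So $fA$ has half the dimension of $fH_k(M)$, and $Q$ has half the dimension of $P''$. Hence $P''\cong\bH(Q)$. The simple $R$-modules are self-dual and $Q\oplus Q^*\cong R^{2r}$, so $Q\cong R^r$.

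The ring $R$ is free over $\bF_2\la b\ra$, so the restriction of $P''$ to $\la b\ra$ is hyperbolic and has Arf invariant zero. The restriction of $P'$ is $P'$ itself. By hypothesis, then, $P'$ has Arf invariant zero, and it is hyperbolic modulo the radical. Now apply Lemma \ref{genus}.
\end{proof}

\section{The construction}

Keep $G$, $k$ and $w$ as in Section 4. Let $W$ be the standard two-dimensional representation of $G$, and let $j$ be the odd member of $\{k,k+1\}$. Put
$$V=W^k,\qquad U=V\oplus(\bR_-)^j,$$
so that $\det U=w$. For a smooth manifold $Y$ on which a subgroup of $G$ acts, a \emph{framing} will mean an equivariant bundle isomorphism $TY\oplus\bR^s\cong Y\times(U\oplus\bR^{s'})$, up to adding trivial summands.

The disk $D(V)$ is a framed $H$-manifold. The restriction of $U$ to $\la b\ra$ is $U_0\oplus\bR^{j-1}$, where $U_0=\bR\oplus(\bR_-)^{2k}$ for $k$ odd and $U_0=(\bR_-)^{2k+1}$ for $k$ even. So the $2k$-sphere $S=S(U_0)$ is a framed $\la b\ra$-manifold, with two fixed points or none.

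The next lemma is a framed version of a bordism construction of Edmonds \cite[\S3]{Ed}.

\begin{lemma}\label{model}
There is a closed framed $2k$-manifold $M$ with a pseudofree $G$-action such that
\begin{enumerate}
\item the points fixed by rotations form a single orbit $G/H$, and
\item as a framed $\la b\ra$-manifold, $M$ is cobordant to $S$ by a cobordism which is a product near its fixed set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_*$ be the cobordism groups of framed free $H$-manifolds. By the Atiyah--Hirzebruch spectral sequence, induction $\pi^s_*\to\Omega_*$ is an isomorphism after inverting $m$. Its composite with the map forgetting the action is multiplication by $m$. The class of $S(V)$ lies in the kernel of the forgetful map, so it has odd order.

Capping off a null-cobordism with copies of $D(V)$, we obtain a closed framed $H$-manifold $M_0$. It has an odd number of fixed points, each with framed neighbourhood $D(V)$, and the action is free elsewhere. After replacing $M_0$ by an odd number of copies of itself, we may assume that its underlying class in the finite group $\pi_{2k}^s$ is $2$-primary, and hence divisible by $m$. After adding a framed manifold of the form $H\times Z$, we may assume that this class is zero.

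Now consider
$$(G\times_HM_0)\ \sqcup\ (G\times_{\la b\ra}S).$$
As a $\la b\ra$-manifold this is the union of $S$, $\la b\ra\times M_0$, and copies of $\la b\ra\times S$. So it satisfies (2).

Let $x_1,\dots,x_{2\nu+1}$ be the fixed points in $M_0$. The composite
$$T_{x_{2i-1}}=V\xrightarrow{\ b\ }V=T_{x_{2i}}\xrightarrow{\ b\ }T_{bx_{2i}}$$
is $H$-linear. It reverses the orientations given by the framing, since $w(b)\det(b|V)=-1$. For $1\leq i\leq\nu$, use it to attach a $1$-handle $G\times_H(D^1\times D(V))$ joining $x_{2i-1}$ to $bx_{2i}$. The framing extends over the handle, because the group of $H$-automorphisms of $U\oplus\bR^{s'}$ has just two components, distinguished by the determinant. These surgeries remove all the fixed points of rotations except the orbit of $x_{2\nu+1}$. They preserve (2), since $b$ acts freely on the handles.
\end{proof}

\begin{proof}[The proof of Theorem A, existence]
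Assume (3), with $n=2k$, and take $M$ from Lemma \ref{model}. Remove small invariant open disks around the singular points, and let $X$ be the orbit manifold of what remains. The framing identifies the stable tangent bundle of $X$ with the pullback of $EG\times_GU\to BG$. By framed surgery in the interior of $X$, we make $X\to BG$ $k$-connected \cite[Theorem 1.2]{Wa}. This preserves both properties in Lemma \ref{model}, and $M$ is now $(k-1)$-connected.

The framing assigns a regular homotopy class of framed immersed spheres to each element of the free abelian group
$$P=H_k(M;\bZ)=\pi_{k+1}(BG,X).$$
This defines $\lambda$ and $\mu$ \cite[Theorems 1.1 and 5.2]{Wa}, and $\lambda$ is non-singular by Poincar\'e duality in $M$. We check the remaining hypotheses of Proposition \ref{hyp}.

Delete from $M$ the open disks around the two fixed points of $H$. Relative to one boundary sphere, the result has a finite free $\bZ H$-chain complex whose only homology is $P$. So $P$ is cohomologically trivial over $H$.

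Next delete from $M$ and $S$ only the disks around the fixed points of $b$, and divide by $\la b\ra$. The two resulting manifolds have $k$-connected maps to $B\la b\ra$, and are framed cobordant relative to the boundary. By Kreck's theorem \cite[Theorem 2]{Kr}, such manifolds become diffeomorphic, compatibly with their framings, after connected sum with copies of $S^k\times S^k$. Since $H_k(S;\bZ)=0$, the restriction of $(P,\lambda,\mu)$ to $\la b\ra$ is stably isometric to a hyperbolic form on a free module. In particular it is projective and has Arf invariant zero.

Thus $P$ is $\bZ$-free and cohomologically trivial over every Sylow subgroup, so it is projective over $\bZ G$ \cite[VI.8]{BrG}. Proposition \ref{hyp} gives $P\cong\bH(\bZ G^r)$.

If $k\geq3$, a basis of the lagrangian $\bZ G^r$ is represented by disjoint framed embedded spheres in the interior of $X$, and surgery on them kills $P$ \cite[\S5]{Wa}. We obtain a smooth pseudofree action on a homotopy $2k$-sphere. This sphere is framed cobordant to $S$, so it bounds an odd-dimensional parallelizable manifold. By \cite[Theorem 5.1]{KM} and the $h$-cobordism theorem, it is diffeomorphic to $S^{2k}$.

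If $k=2$, the same surgeries can be done topologically, because $\pi_1X$ is finite \cite[Chapters 5 and 11]{FQ}. The result is a homotopy $4$-sphere, which is homeomorphic to $S^4$ by Freedman's theorem. The action is unchanged near the singular points, so it is locally linear. This proves (2), and (2) obviously implies (1).
\end{proof}

\begin{remark}
For $n\equiv0\pmod4$, the double of the final manifold $X$ along its lens space boundary has universal cover $S^{n-1}\times\bR$. Its fundamental group is $D_m*_HD_m\cong\bZ\rtimes D_m$, where $b$ acts on $\bZ$ by $-1$. So the non-existence statement for cocompact actions in \cite[Theorem 8.3]{HP} needs the same exception as \cite[Theorem 7.11]{HP}.
\end{remark}

\section{Periodic groups}

Now let $G$ be any finite group. For the existence part of Theorem B we transfer the surgery problem for a Swan complex along a line bundle, an idea taken from \cite{HP}.

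\begin{proof}[The proof of Theorem B, necessity]
Let $G$ act pseudofreely on $S^n$, $n\geq3$. We have seen that \eqref{borel} excludes $(\bZ/2)^2$. For $p$ odd, the numbers $r,r_i\in\{-1,0\}$ all have the parity of $n$. The right side of \eqref{borel} then vanishes, which excludes $(\bZ/p)^2$. So the Sylow subgroups of $G$ are cyclic or generalized quaternion.

Suppose that $G$ contains $D_p=\la a,b\ra$. By Theorem A, $2$ has odd order modulo $p$. By the theorems of Burnside and Brauer--Suzuki, $b$ is central modulo the largest normal subgroup $O$ of odd order. Hence $a\in O$. The subgroups of order $p$ in $O$ are conjugate in $O$, so $G=O\cdot N_G(\la a\ra)$, and this normalizer has odd index. If $4$ divided $|G|$, the normalizer would contain an element $c$ with $c^2=b$. Since $c$ permutes the two fixed points of $a$, its square would fix them, contrary to Lemma \ref{nofix}.
\end{proof}

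\begin{proof}[The proof of Theorem B, sufficiency]
In case (1) there is a free action \cite{MTW}. So assume (2), with $G$ containing some $D_p$. Let $w\colon G\to\{\pm1\}$ be the surjection, and put $K_0=K\cap\ker w$ for $K\leq G$. All involutions of $G$ are conjugate, and we write $b$ for any one of them.

By work of Madsen, Thomas and Wall (see \cite[Theorem 3.1]{Ha1}), there is a finite free $G$-complex $\Sigma\simeq S^{n-1}$, for some $n=2k\geq8$ divisible by $4$, with a smooth degree one normal map $N\to\Sigma/G$ whose normal invariant over $\Sigma/\la b\ra$ is that of real projective space. Its obstruction $\sigma$ lies in the weakly simple group $L'_3(\bZ G)$ \cite[\S4]{Ha1}, which is a finite $2$-group \cite{Wa6}. Write $\sigma_K$ for its restriction to $K$, and $\sigma^h$, $\sigma_K^h$ for the images in $L^h_3$. Thus $\sigma^h_{\la b\ra}=0$.

For $K$ of even order, passing to the interval bundle defined by $w$ gives a homomorphism
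$$\tau\colon L_3^h(\bZ K)\to L_0^h(\bZ K_0\to\bZ K,w)$$
which commutes with induction \cite[\S\S11--12]{Wa}. The element $\tau(\sigma^h_K)$ is the surgery obstruction of the normal map of pairs $\widetilde N\times_KI\to\Sigma\times_KI$, where $I=[-1,1]$ and $\widetilde N$ is the induced $G$-cover. We shall prove that $\tau(\sigma^h)=0$.

First let $K\cong D_d$ with $d>1$. Then $2$ has odd order modulo $d$. Since $L^h_3(\bZ K_0)=0$ \cite{Ba}, the map of pairs is normally cobordant to a $k$-connected map $X\to\Sigma\times_KI$ which is a homotopy equivalence on the boundary. The boundary of $\widetilde X$ consists of two homotopy spheres, exchanged by the reflections. Coning them off gives a closed $(k-1)$-connected topological $K$-manifold $M$ on which the reflections act freely.

The surgery kernel is the form on $P=H_k(M;\bZ)$, and its class in $L_0^h(\bZ K,w)$ maps to $\tau(\sigma^h_K)$. Its restriction to $\la b\ra$ maps to $\tau(\sigma^h_{\la b\ra})=0$, and so comes from $L_0(\bZ)$. That group is generated by $E_8$, which has Arf invariant zero. By Proposition \ref{hyp}, $P$ is hyperbolic. Hence $\tau(\sigma^h_K)=0$.

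For $G$ itself, Dress induction in the form \cite[Theorem 1.8]{Ha1} gives
$$\sigma=\sum c_K\Ind_K^G\sigma_K,\qquad c_K\in\bZ_{(2)},$$
summed over the $2$-hyperelementary subgroups $K$. Each of these is cyclic, or of the form $D_d\times\bZ/u$ with $d>1$ and $u$ odd and coprime. In the cyclic case $\Sigma/K$ is homotopy equivalent to a lens space. Then $\sigma^h_K$ is detected on the Sylow $2$-subgroup, and so it vanishes (see the proof of \cite[Corollary 3.3]{Ha1}).

In the other case, the idempotents of the $2$-local Burnside ring split $L'_3(\bZ K)$ into components indexed by the divisors $d'$ of $du$. If no element of $K$ inverts $\bZ/d'$, the component is torsion-free \cite[Lemma 4.2]{Ha1}, and hence zero. The sum of the remaining idempotents, those with $d'\mid d$, is $u^{-1}[K/D_d]$. Therefore $\sigma_K=u^{-1}\Ind_{D_d}^K\sigma_{D_d}$.

It follows that $\sigma^h$ is an integral combination of the elements $\Ind_K^G\sigma^h_K$ with $K$ dihedral, and so $\tau(\sigma^h)=0$. Surgery now yields a compact manifold pair $(X,\partial X)\simeq(\Sigma\times_GI,\Sigma/G_0)$. Coning off the two boundary components of $\widetilde X$ gives a topological homotopy $n$-sphere, which is homeomorphic to $S^n$. The group $G$ acts on it freely away from the two cone points.
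\end{proof}

\begin{remark}
Theorem B does not hold for locally linear actions. The affine group $\bZ/7\rtimes\bZ/6$ satisfies (2). In any pseudofree action on $S^n$, $n\geq3$, its subgroup of order $21$ fixes the two fixed points of $\bZ/7$. That subgroup has no free linear representation.
\end{remark}

\end{document}
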